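# Steiner Point Removal with Distortion $\tilde O(\sqrt{\log k})$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every edge-weighted graph with $k$ terminals has a minor on the terminals that preserves all terminal distances within a factor $O(\sqrt{\log k}\,(\log\log k)^4)$. The best previous bound was $O(\log k)$. The new bound matches the known $\Omega(\sqrt{\log k})$ lower bound up to the $\log\log$ factors.

## 1. Introduction

Let $G=(V,E,w)$ be a connected graph with positive edge weights, shortest-path metric $d$, and a set $T$ of $k$ terminals. A *terminal minor* $G'$ is obtained by partitioning $V$ into connected sets, each containing exactly one terminal, and contracting each set to its terminal. An edge $xy$ of $G'$ gets weight $d(x,y)$, so $d_{G'}\ge d$ on $T$. The *distortion* is the maximum of $d_{G'}(x,y)/d(x,y)$ over distinct terminals. The Steiner Point Removal problem asks for the least distortion $\alpha(k)$ that can always be achieved.

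**Previous results.** Gupta [Gup01] obtained distortion 8 for trees. Chan, Xia, Konjevod and Richa [CXKR06] showed this is tight and posed the general problem. Graphs excluding a fixed minor admit constant distortion [CCL+24]. For general graphs:

- Kamma, Krauthgamer and Nguyễn [KKN15] proved $\alpha(k)=O(\log^5k)$. Cheung [Che18] improved this to $O(\log^2k)$, and Filtser [Fil18] to $O(\log k)$.
- Englert et al. [EGK+14] obtained $O(\log k)$ for the easier version in which the minor is random and distances are preserved in expectation.
- Chen and Tan [CT24] proved $\alpha(k)=\Omega(\sqrt{\log k/\log\log k})$. Chandrasekaran, Chekuri, Chen and Zhu [CCCZ26] recently gave instances requiring distortion $\Omega(\sqrt{\log k})$.

We show that the lower bound is essentially the truth.

**Theorem 1.** *Every connected edge-weighted graph with $k\ge3$ terminals has a terminal minor of distortion $O(\sqrt{\log k}\,(\log\log k)^4)$. Consequently $\alpha(k)=(\log k)^{1/2+o(1)}$.*

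The theorem is existential. We do not claim a polynomial-time algorithm.

**Overview.** We rescale the graph locally by the distance to the nearest terminal. The task then becomes joining nearby vertices by about $L=\sqrt{\log k}$ short edges of the minor. We use two mechanisms.

- If only $e^{\tilde O(L)}$ relevant paths pass near any point, exponential shifts and the Local Lemma join the ends of each path through $\tilde O(L)$ clusters (Section 6).
- Where the graph is dense, we sample hubs at rate $e^{-\Theta(L)}$ and join them by a spanner of stretch $O(L)$ (Section 3). The paths realizing the spanner edges are so rare that they can be laid over the first clustering. Each route then suffers only $O(L)$ collisions (Section 7).

Rarity fails at bottlenecks. These are few, and we treat them recursively, in $O(\log k)$ levels. Sections 4 and 5 combine the levels with only a $\operatorname{poly}(\log\log k)$ loss.

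**Tools.** Besides Chernoff bounds and the symmetric Lovász Local Lemma, we use three known results.

- **(T1)** [KNZ14] $G$ has a weighted minor with $O(k^4)$ vertices that contains $T$ and preserves terminal distances exactly.
- **(T2)** (Cluster aggregation [BCF+23].) Let a connected graph with edge lengths be partitioned into at most $n$ clusters, each inducing a subgraph of diameter at most $\delta$. Let $P$ be a nonempty set of vertices. The clusters can be merged into groups such that each group contains some $p\in P$, and every vertex $v$ of the group is within distance $\operatorname{dist}(v,P)+O(\delta\log n)$ of $p$ inside the group.
- **(T3)** (Moore bound.) A graph with $N$ vertices and girth more than $2L$ has at most $N^{1+1/L}+N$ edges.

We also borrow several ideas. Exponential shifts are from [MPX13], and were combined with the Local Lemma in [Fil19]. Tail bounds on the number of clusters meeting a path were introduced in [KKN15]. Lemma 5 combines the greedy spanner [ADD+93] with the sampling argument of [KKT95]. Regrowing earlier regions is in the spirit of the buffers of [CCL+24].

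## 2. Preliminaries

By (T1), assume $n=|V|=O(k^4)$. We may also assume that $n$ exceeds any fixed constant, since otherwise [Fil18] suffices. Logarithms are natural unless marked otherwise. Put
$$L=\lceil\sqrt{\log n}\rceil,\qquad A=e^L,\qquad h=\lceil\log_2\log_2n\rceil+1,\qquad m=2^h,\qquad s=\log^4n.$$
Then $n^{1/L}\le A$, and $A$ exceeds every fixed power of $\log n$. We prove distortion $O(h^4L)$.

### Rescaling

Let $D(v)=d(v,T)$. Let $G^\circ=G-T$, with edge lengths
$$\ell(uv)=\frac{h\,w(uv)}{\min(D(u),D(v))}.$$
From now on *length*, *distance* and *ball* refer to $\ell$, while *weight* and $d$ refer to $w$. The *diameter* of a vertex set is that of the subgraph of $G^\circ$ it induces.

The *height* $\eta(v)=h\log D(v)$ satisfies $|\eta(u)-\eta(v)|\le\ell(uv)$. Hence, along a path of length $r$ from $v$,
$$D\text{ stays within a factor }e^{r/h}\text{ of }D(v),\quad\text{and the weight is at most }\tfrac rh e^{r/h}D(v).\tag{1}$$

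A *unit path* is a path of length at most 1, possibly a single vertex. By deleting edges greedily, a path of length $r$ can be cut into at most $r+1$ unit paths.

For $v\notin T$, fix a successor $\operatorname{next}(v)$ on a minimum-weight path to $T$. The edge to it has weight $D(v)-D(\operatorname{next}(v))$. If this edge lowers the height by $x\le h$, its length is $h(e^{x/h}-1)\le2x$.

### Exponential shifts

**Lemma 2.** *Let $\delta_z$ be finitely many independent exponential variables of rate $\gamma$. For $1\le i\le N$, let $b_i\in\mathbb R$ and $a_{z,i}\in[-\infty,\infty)$, and put $W_i=\max(b_i,\max_z(\delta_z+a_{z,i}))$. Let $Z$ count the indices $z$ with $\delta_z+a_{z,i}\ge W_i-2/\gamma$ for some $i$. Then $\Pr[Z>16(N+x)]\le e^{-x}$ for all $x\ge0$.*

*Proof.* Ties have probability zero. Let $I$ be the set of indices that attain some $W_i$, so $|I|\le N$.

Fix a candidate set $I$, and values $(\delta_z)_{z\in I}$ such that every member of $I$ attains a maximum when the other indices are ignored. Below, $\sum_I\int$ ranges over these choices, with the product exponential measure. For $z\notin I$, let $u_z$ be the value above which $\delta_z$ would raise some maximum, and let $q_z=\Pr[\delta_z>u_z]$.

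The set of winners is $I$ exactly when $\delta_z<u_z$ for all $z\notin I$. Such a $z$ is counted by $Z$ when $\delta_z\in[u_z-2/\gamma,u_z)$, which has probability at most $(e^2-1)q_z\le7q_z$. Therefore
$$\mathbb E\,(15/14)^{Z-|I|}\le\sum_I\int\prod_{z\notin I}(1-q_z/2).$$
Now consider the experiment in which each index is first deleted with probability $1/2$. Summing over its possible sets of winners gives
$$\sum_I\int2^{-|I|}\prod_{z\notin I}(1-q_z/2)=1.$$
So the expectation is at most $2^N$. Apply Markov's inequality, using $(15/14)^{15}>e$. ∎

In our applications a *source* $z$ has *score* $\text{const}+\delta_z-\operatorname{dist}(z,v)$ at a vertex $v$, and $v$ joins the source of highest score. The winner at $v$ also wins along a shortest path from itself to $v$, so clusters are connected. At any vertex within distance $1/\gamma$ of $v$, its score is within $2/\gamma$ of the maximum. Thus Lemma 2 bounds the number of clusters meeting a union of $N$ balls of radius $1/\gamma$.

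### Atoms

**Lemma 3.** *$V\setminus T$ can be partitioned into* atoms*, each with an integer* band*, so that:*

1. *Atoms have diameter $O(1)$, and a vertex of band $j$ has height in $[3j,3j+4)$.*
2. *Each atom contains a* portal*: a vertex $v$ such that $\operatorname{next}(v)$ is a terminal or has a lower band.*
3. *Every unit path lies in two consecutive bands and meets $O(\log^3n)$ atoms.*

*Proof.* Cluster $G^\circ$ by exponential shifts, with every vertex a source and $\gamma=4\log^2n$. With positive probability, all shifts are at most $1/(2\log n)$ and every ball of radius $1/\gamma$ meets $O(\log n)$ clusters. The clusters then have diameter at most $1/\log n$, and a unit path meets $O(\log^3n)$ of them.

Give each cluster the band $\lfloor\frac13\min\eta\rfloor$. If the bands of two vertices differ by at least 2, their heights differ by more than 1.

From a vertex of band $j$, walk to the lowest vertex of its cluster, and then follow $\operatorname{next}$ until reaching a portal. This walk stays in band $j$. Its second part loses less than 3 in height, so the walk has length at most 7. Apply (T2) to each component of each band, with $P$ its set of portals. The resulting groups are the atoms. ∎

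In particular, a path of length $O(h)$ meets at most $s$ atoms. A *window* is a pair of bands $\{j,j+1\}$, and its *parity* is that of $j$.

**Lemma 4 (growth step).** *Let $X$ be a union of atoms, let $U\subseteq V\setminus T$ be disjoint from $X$, and fix a parity. There is a union of atoms $W\subseteq X$, partitioned into* blocks*, such that:*

1. *Each block has diameter $O(1)$, contains a whole atom of its lowest band, and has an* attaching edge *of length at most 1 to $U$.*
2. *If a unit path in $U\cup X$ meets $U$ and lies in a window of the given parity, then it lies in $U\cup W$.*

*Proof.* The windows of the given parity are disjoint, so we treat each window $\{j,j+1\}$ separately. Let $Z\subseteq X$ consist of the vertices reachable from $U$ by a unit path whose later vertices lie in $X$ and in the window. Shortest such paths give a rooted forest on $Z$ whose roots are adjacent to $U$. Assign vertices to blocks in five steps.

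- (a) Each atom containing a root starts a block.
- (b) Repeatedly, an unassigned vertex of $Z$ of band $j+1$ whose parent is assigned joins its parent's block.
- (c) Simultaneously, each unassigned atom of band $j$ that contains a vertex of $Z$ with an assigned parent joins the block of one such parent.
- (d) Each remaining vertex of $Z$ joins the block of its first assigned ancestor.
- (e) In each partly assigned atom, the remaining vertices join the nearest assigned vertex of that atom, along a shortest-path forest.

Each step keeps blocks connected and adds $O(1)$ to their diameter. Property 2 holds because $Z\subseteq W$.

The ancestor used in (d) must have been assigned in (c), since otherwise its child would have been assigned by the end of (c). Step (e) adds no new band to a block. So every block that meets band $j$ contains a whole atom of band $j$. Every other block contains its starting atom, of band $j+1$. ∎

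Fix an absolute constant $c\ge2$ such that atoms and these blocks have diameter at most $c-1$.

## 3. A spanner that survives sampling

A *link* is the set of atoms met by a path of length at most $20ch$ between two distinct atoms, with those two atoms designated as its *ends*. A link has at most $s$ atoms, so there are at most $n^{s+2}$ links. The *band* of a link, or of its pair of ends, is the larger band of its ends.

Let $\mathcal E$ be a set of links with distinct pairs of ends, viewed as a graph on the atoms. A *cable* is a simple path of at most $2L$ links of $\mathcal E$, all of the same band.

In the *sampling experiment*, each atom is *active* with probability $p=A^{-20}$, and each link of $\mathcal E$ tosses a coin that succeeds with probability $1/A$. All choices are independent. A link is active if its coin succeeds and both its ends are active. A cable is active if all its links are.

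**Lemma 5.** *There are sets of atoms $Y_0,\dots,Y_m$, with $Y_0$ the set of all atoms and $Y_m=\emptyset$, and a set $\mathcal E$ as above, such that:*

1. *Each atom belongs to at most $A^{25}$ links of $\mathcal E$.*
2. *With probability $1-o(1)$ the following holds for all $i<m$. If two active atoms of $Y_i$ are the ends of a link disjoint from $Y_{i+1}$, and are not adjacent in $\mathcal E$, then an active cable joins them.*

*Proof.* Let $J=\lceil10\log n\rceil$. The *thin experiment* uses probabilities $p_0=p/J$ and $1/(AJ)$ instead. Call a pair of atoms, and every link with these ends, *covered* if either:

- the pair is adjacent in $\mathcal E$; or
- with probability at least $1/2$ in the thin experiment, the pair is joined by a cable whose coins succeed and whose inner nodes are active.

The real experiment dominates the union of $J$ independent thin experiments. By a union bound over pairs, property 2 therefore follows once all the relevant links are covered.

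Start with $\mathcal E=\emptyset$. It only grows, so covered links stay covered. Given $Y=Y_i$, we build $Y'=Y_{i+1}$ in rounds, starting from $Y'=\emptyset$.

In a round, consider the uncovered links that have both ends in $Y$ and avoid $Y'$. Let $N$ be their number, and stop if $N=0$. Add to $Y'$ every atom that lies in more than $AN/|Y|$ of these links, and discard the links containing such an atom. At most $s|Y|/A$ atoms are added.

Put $\pi=A^3|Y|/(p_0N)$. Treat each pair of atoms with $\mu\ge1$ remaining links independently: with probability $\min(1,\mu\pi)$, add a uniformly random one of its links to $\mathcal E$. Each link is added with probability at most $\pi$. The expected number of new links containing a given atom is thus at most $\pi AN/|Y|=A^{24}J$. With probability $1-o(1)$, this number is at most $2A^{24}J$ for every atom.

We claim that in expectation only $o(N)$ of the remaining links stay uncovered. Pairs with $\mu\pi\ge1$ become adjacent. For the other pairs, run a thin experiment and scan, in a fixed order, the pairs with both atoms active. Call a scanned pair *tested* if it is not joined by a path of at most $2L$ previously kept pairs of its band. *Keep* a tested pair if one of its links was added and that link's coin succeeds. Given the past, this has probability $\mu\pi/(AJ)$.

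The kept pairs of one band form a graph of girth more than $2L$, and each atom occurs in pairs of $O(h)$ bands. By (T3), the expected number of kept pairs is $O(hAp_0|Y|)$. Hence
$$\mathbb E\sum_{\text{tested}}\mu=\frac{AJ}{\pi}\cdot O(hAp_0|Y|)=O(hJ/A)\,p_0^2N.$$
Conditional on the new $\mathcal E$, each pair that is still uncovered is tested with probability at least $p_0^2/2$. The claim follows.

So we can choose an outcome that satisfies the bound $2A^{24}J$ and at least halves $N$. After $O(s\log n)$ rounds we have $N=0$ and $|Y'|\le|Y|/2$. Thus $Y_m=\emptyset$, and each atom lies in $O(ms\log n\cdot A^{24}J)\le A^{25}$ links of $\mathcal E$. ∎

Fix these sets. **Sections 4–6 do not depend on the outcome of the sampling experiment.**

## 4. Regions and types

We remove the atoms in a sequence of possibly empty *regions* $W_1,W_2,\dots$. A vertex of $W_t$ has *time* $t$, and $X_t=\bigcup_{t'\ge t}W_{t'}$. Put
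$$K=2ch+h+1,\qquad q=2\lceil A^{25}\rceil.$$
Take a complete binary tree of height $h$, with leaves labelled $m-1,\dots,0$ from left to right. Visit its nodes in post-order. Each node creates two regions, so there are fewer than $4m$ regions.

**At leaf $i$.** While some ball of radius $K$ in the remaining induced graph meets at least $q$ atoms of $Y_i$, take shortest paths in that graph from its centre to $q$ of them. Remove all atoms met by these paths, and call their union a *cell*. A cell has at most $qs$ atoms and diameter at most $2(K+c)$.

The cells together form the *dense region* of the leaf. The remaining atoms of $Y_i$ then form its *sparse region*. In both regions, each atom is declared a block.

**At an internal node.** Apply Lemma 4 twice, once for each parity. Each time, $X$ is the remaining set and $U$ is the union of the regions created so far in the node's subtree.

All of $Y_{i+1}$ is removed before leaf $i$ is visited, and every atom is eventually removed. The blocks partition $V\setminus T$.

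**Types.** A vertex in the dense region of leaf $i$ has *type* $i$. A vertex in a sparse region has its own atom as its type. A growth block inherits the type of the other end of its attaching edge.

Each type $\tau$ originates in a leaf region $W_t$, and we write $X_\tau=X_t$. Following attaching edges gives:

> **(2)** A vertex of type $\tau$ is joined to a vertex of type $\tau$ in that leaf region by a path inside $X_\tau$. The path crosses at most $2h$ growth blocks and has length at most $2ch$.

A *record* of a directed path is a vertex whose time is smaller than the times of all earlier vertices. The first vertex is a record.

**Lemma 6.** *A unit path has at most $4h+2$ records.*

*Proof.* Let $u$ be the first vertex. Suppose a record $x$ lies in a region of a non-root node, whose parent is $I$. The vertices from $u$ to $x$ have time at least that of $x$. So when $I$ is visited, each of them is either still present or in a region of the subtree of $I$.

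By Lemmas 3 and 4, the two growth steps at $I$ absorb the rest of this subpath. Hence $u$ belongs to a region in the subtree of $I$. At most $h$ internal nodes $I$ have this property. Each has two children with two regions each, and the root has two further regions. Different records lie in different regions. ∎

**Lemma 7.** *Fix $v\in X_t$. Consider the paths of length at most $h+1$ from $v$ that end at a vertex of time at most $t$ and otherwise lie in $X_t$. Their last vertices have at most $mq$ types.*

*Proof.* There are at most $m$ dense types. Suppose a last vertex has type $\tau$, an atom in the sparse region of leaf $i$. The whole path lies in $X_\tau$. By (2), the atom $\tau$ meets the ball of radius $K$ around $v$ in $G^\circ[X_\tau]$. The removal of cells at leaf $i$ had finished, so fewer than $q$ atoms of $Y_i$ meet this ball. ∎

## 5. A locally sparse subgraph

A *request* of time $t$ is a unit path from some $x\in W_t$ to some $y\ne x$ of time at most $t$, with all vertices other than $y$ in $X_t$. Its *body* is the path without $y$. Its *class* is $(t,\operatorname{type}(x),\operatorname{type}(y))$.

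In each class, select a maximal family of requests whose bodies are pairwise at distance more than $2h$ in $G^\circ[X_t]$. Call the selected bodies *bridges*.

A ball of radius $h$ in $G^\circ[X_t]$ meets at most one bridge from each class of time $t$. By Lemma 7, it meets bridges from at most $(mq)^2$ such classes. Since $X_t\subseteq X_{t'}$ for $t'\le t$, we get:

> **(3)** A ball of radius $h$ in $G^\circ[X_t]$ meets at most $4m(mq)^2=A^{O(1)}$ bridges of time at most $t$.

Let $H$ be the spanning subgraph of $G^\circ$ formed by the edges inside blocks, the edges inside cells, and the edges of bridges. Choose as *net points*:

- both ends of every bridge;
- one vertex in every atom of every cell;
- one vertex in every block that lies in no cell and meets no bridge.

A block of the last kind is a component of $H$. Every vertex is within $H$-distance $c$ of a net point.

**Lemma 8.** *For every constant $r$, each ball of radius $r$ in $H$ contains $A^{O(h)}$ net points.*

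*Proof.* We first count the bridges that meet the ball. Let $P$ be a path in $H$ of length at most $r$ from the centre to a bridge $\beta$.

Cut $P$ just before each of its records, and just after each record of the reversed path. A record of $P$ is also a record of any subpath containing it. So Lemma 6 shows that there are $O(h)$ pieces.

Each cut edge joins different regions, so it belongs to a bridge. Associate with each piece a bridge containing the next cut edge, and associate $\beta$ with the last piece.

Consider a piece whose least time is $t$. It lies in $X_t$. Either its last vertex has time $t$, or the following vertex has smaller time. A bridge of time $t'$ lies in $X_{t'}$, so the associated bridge has time at most $t$.

Suppose we know the atom containing the first vertex of the piece. There are at most $4m$ choices for $t$. By (3), there are $A^{O(1)}$ choices for the associated bridge, since $r+c\le h$. There are then at most $s$ choices for the atom in which the next piece starts. Altogether there are $M=A^{O(h)}$ choices for $\beta$.

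A cell that meets the ball either contains the centre or meets one of these $M$ bridges. So the ball contains at most $2M+(1+sM)qs+1$ net points. ∎

## 6. A forest that serves the sparse subgraph

Call a pair of vertices *local* if they lie in a common block, or are net points at $H$-distance at most $10c$. In a forest rooted at the terminals, $\operatorname{dep}(v)$ denotes the weight of the path from $v$ to its root.

**Lemma 9.** *$G$ has a spanning forest $F$, with one tree rooted at each terminal, such that:*

1. *$D(v)\le\operatorname{dep}(v)=O(D(v))$ for every $v$.*
2. *Every local pair $u,v$ is joined by a walk consisting of $O(hL)$ paths of $F$, each of length $O(1)$, connected by single edges. The walk stays within distance $O(1)$ of $u$.*

*Proof.* The *rank* of a block, and of each of its vertices, is the lowest band in the block. Each block contains a portal in that band. Fix one and call it the block's *exit*. Its successor is a terminal or has lower rank. A vertex of rank $j$ has height $3j+O(1)$.

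For each local pair of distinct net points, fix a shortest path in $H$ and cut it into $O(1)$ unit paths, called *strands*. By Lemma 8, any $H$-ball of constant radius meets $A^{O(h)}$ strands. Put $\gamma=ChL$ for a large constant $C$.

We form disjoint connected clusters in passes, one for each rank, in increasing order. A vertex is *free* until it is clustered. After pass $j$, no vertex of rank at most $j$ is free.

Each strand maintains a *network*. It consists of a set $\mathcal K$ of clusters and at most $|\mathcal K|+1$ free subpaths of the strand, called *segments*. These clusters and segments contain both ends of the strand, and edges of the strand join them into a connected whole. Initially $\mathcal K=\emptyset$, and the strand itself is the only segment.

**Pass $j$.** For every segment containing a vertex of rank $j$, pick one such vertex. Walk from it along a shortest path in its block towards the exit. Stop at the exit or just before the first clustered vertex, whichever comes first. Call this walk a *feeder*, and place a source at its end.

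Give the sources independent exponential shifts of rate $\gamma$. The score of a source $z$ at a free vertex $v$ is $c+\delta_z-\operatorname{dist}(z,v)$, with distance measured in the free part of $H$. Each free vertex joins the source of highest score, provided this score is nonnegative. This clusters every feeder entirely, and also every segment containing a vertex of rank $j$.

Next consider each block of rank $j$. If it is still entirely free, it becomes a cluster. Otherwise its free vertices join the nearest clustered vertex of the block, along a shortest-path forest. No segment is affected by this step.

Finally update each network. Add to $\mathcal K$ all new clusters that meet its segments, and replace the segments by their maximal free subpaths. Keep the at most two segments containing ends of the strand, and only as many others as are needed for a spanning tree on $\mathcal K$.

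**Choosing the shifts.** We require that:

- every shift is at most 1;
- every feeder meets $O(\gamma)$ new clusters;
- the segments of every strand together meet $O(|\mathcal K|+\gamma)$ new clusters.

Under the first requirement, a cluster grown from a source has radius at most $2c$ around it, including later additions inside blocks. So a cluster created in pass $j$ has heights $3j+O(1)$, and each network changes in only $O(1)$ passes. By induction, $|\mathcal K|=O(\gamma)$ throughout.

A feeder is covered by $O(\gamma)$ balls of radius $1/\gamma$ in the free graph. The segments of a strand are covered by $|\mathcal K|+1+\gamma$ such balls. For each feeder and each strand, take the bad event of Lemma 2 with $b_i=0$ and $x=\gamma$, using only the sources within $H$-distance $2c$ of it. No other source can win there if all shifts are at most 1. Add the bad events $\delta_z>1$.

Every bad event has probability at most $e^{-\gamma}$. It shares variables with $O(\gamma)A^{O(h)}$ others, where the constant in the exponent does not depend on $C$. For $C$ large, the Local Lemma gives shifts avoiding all bad events.

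**The forest.** In each cluster take a shortest-path tree rooted at its source, or at its exit if the cluster was formed from a whole block. If the root is the exit of its block, attach it to its successor. Otherwise attach it to the clustered vertex that stopped its feeder. The new edge leads to a terminal or to a cluster from an earlier pass.

A path to a root of $F$ thus visits clusters from strictly decreasing passes. Leave aside the edges from exits to their successors. By (1), the cluster from pass $j$ contributes weight $O(e^{3j/h}/h)$. For a path starting at $v$, these contributions sum to some $B=O(D(v))$. Each successor edge decreases $D$ by exactly its weight, so those edges have total weight at most $D(v)+B$. This proves property 1.

At the end no segments remain. So every local pair of net points is joined through $O(\gamma)$ clusters of its networks.

Now let $u,v$ lie in one block. If the block became a cluster, we are done. Otherwise $u$ lies in a cluster grown from a source. The feeder of that source leads through $O(\gamma)$ clusters to a network, and from there to both ends of the corresponding path between net points. The nearer end $z_u$ is within $H$-distance $2c+c+5c=8c$ of $u$. Define $z_v$ likewise.

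A net point within $H$-distance $c$ of $u$ forms a local pair with each of $z_u$ and $z_v$. So $u$ and $v$ are joined through $O(\gamma)$ clusters, all within distance $O(1)$ of $u$. Crossing each cluster along its tree gives property 2. ∎

## 7. Laying the active links over the forest

For a terminal minor $G'$, let $f(v)$ be the terminal to which $v$ is contracted. Put $\Delta(u,v)=d_{G'}(f(u),f(v))$.

**Lemma 10.** *With probability $1-o(1)$ over the sampling experiment, there is a terminal minor such that:*

1. *$d(v,f(v))=O(L)D(v)$ for every vertex $v$;*
2. *$\Delta(u,v)=O(hL)D(u)$ for every local pair $u,v$;*
3. *$\Delta(u,v)=O(L)D(u)$ whenever $u,v$ lie in atoms of one active cable.*

*Proof.* We identify a set of atoms with its union. Its *sink* is a fixed vertex of least depth in $F$, and $\operatorname{low}(\cdot)$ denotes that depth.

**Step 1: objects.** Before the sampling experiment, mark each link of $\mathcal E$ with probability $A^{-12}$. The *star* $S_a$ consists of the atom $a$ and all marked links with end $a$. We can fix a marking such that:

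- (S1) each atom lies in at most $A^{14}$ stars;
- (S2) each atom outside $S_a$ lies in at most $A^{13}$ links of $\mathcal E$ with end $a$;
- (S3) at most $A^{13}$ links $e\in\mathcal E$ with end $a$ have $\operatorname{low}(e)<\operatorname{low}(S_a)$.

Here (S1) follows from Lemma 5 and a Chernoff bound. For (S2) and (S3), a fixed family of more than $A^{13}$ links has no marked member with probability at most $e^{-A}$. Apply this to the links at $a$ through a given atom, and to the lowest links at $a$.

The *objects* are the stars and the links of $\mathcal E$. The star $S_a$ is active when $a$ is. Order the objects by increasing $\operatorname{low}$, putting stars first in ties and breaking other ties arbitrarily.

An object $o$ has diameter $O(h)$. By (1), any two of its vertices are at $d$-distance $O(\operatorname{low}(o))$.

Fix a spanning tree of $o$, directed towards its sink, in which every atom induces a subtree and every directed path meets at most $2s$ atoms. Such a tree is obtained by breadth-first search on the adjacency graph of the atoms of $o$.

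**Step 2: pointers.** A set $\mathcal O$ of objects defines a pointer at every non-terminal $v$. The *top object* of $v$ is the first object of $\mathcal O$ containing $v$, if there is one. If $v$ has a top object and is not its sink, then $v$ points to its parent in that object's tree. Otherwise $v$ points to its parent in $F$, and we call this a *forest step*.

Put $\psi_o=(\operatorname{low}(o),\text{position of }o)$, with positions starting at 1. Let $\psi(v)=\psi_o$ if $v$ has top object $o$, and let $\psi(v)=(\operatorname{dep}(v),0)$ if it has none.

In lexicographic order, $\psi$ never increases along a pointer. A forest step lowers its first coordinate $\psi_1$ by at least the weight of the step. While $\psi$ is constant, the pointers follow one tree. So all pointer paths end at terminals. Moreover:

> **(4)** If a pointer path starts at $v$ and sees $r$ distinct top objects, its ends are at $d$-distance $O((r+1)\,\psi_1(v))$.

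Our minor contracts the pointer trees defined by the set of *all active objects*.

**Step 3: tests.** A *test* consists of a connected subgraph $\Gamma_0$, a set of $b$ *base points*, and an initial set of objects $\mathcal O_0$. There are two kinds.

- $\Gamma_0$ is a single non-terminal, or the walk given by Lemma 9 for a local pair. The base points are that vertex, or the ends of the walk's forest paths. Here $b=O(hL)$ and $\mathcal O_0=\emptyset$.
- $\Gamma_0$ is the union of the subgraphs induced by the links of a cable. Here $b=0$, and $\mathcal O_0$ consists of these links and the stars of their ends.

There are at most $2n^2+2Ln(A^{25})^{2L}=e^{O(L^2)}$ tests.

Fix a test, and let $D_*$ be the largest depth in $\Gamma_0$. All vertices of $\Gamma_0$ have depth $\Theta(D_*)$, and $\Gamma_0$ meets $(\log n)^{O(1)}$ atoms.

**Step 4: exploration.** Let $\mathcal O\supseteq\mathcal O_0$ be any set of $O(L)$ objects, and use its pointers. From a vertex $v$, follow pointers until a forest step arrives at a vertex of depth at most $D_*/n$. Call that vertex $\operatorname{end}(v)$. The path before it is the *trajectory* of $v$.

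Build a connected graph $\Gamma=\Gamma(\mathcal O)$ from $\Gamma_0$ by applying two rules exhaustively, in a fixed order.

- (R1) Add the trajectory of a vertex of $\Gamma$.
- (R2) Suppose $v\in\Gamma$ has top object $o$, and this rule has not been used for the pair $(o,\operatorname{end}(v))$. Add the path from $v$ to the sink of $o$ in the tree of $o$.

All vertices of $\Gamma$ satisfy $\psi_1\le D_*$.

*Claim: $\operatorname{end}(\cdot)$ takes at most $b+|\mathcal O|$ values on $\Gamma$, and $\Gamma$ meets $(\log n)^{O(1)}$ atoms.*

The *stem* of a vertex is its path in $F$ towards the root, up to the first later vertex of depth at most $D_*/n$. A vertex of $\Gamma$ with no top object either lies in $\Gamma_0$ or was reached by a forest step. By induction, every forest step from a vertex of $\Gamma$ lies on the stem of a base point, or on the stem of the sink of an object $o\in\mathcal O$ with $\operatorname{low}(o)\le D_*$. This proves the first assertion.

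Since $D=\Theta(\operatorname{dep})$, the part of a stem within one factor-2 range of depths has length $O(h)$. So each of these stems meets $(\log n)^{O(1)}$ atoms. Rule (R2) is used at most $|\mathcal O|(b+|\mathcal O|)$ times, and adds at most $2s$ atoms each time.

Every other atom of $\Gamma$ is reached by a run of non-forest steps from an atom already counted. Such a run meets at most $2s|\mathcal O|$ atoms, and its sequence of atoms depends only on its starting atom. The claim follows.

**Step 5: only $O(L)$ active objects matter.** Suppose the objects of $\mathcal O_0$ are active, and start with $\mathcal O=\mathcal O_0$. While some atom meeting $\Gamma(\mathcal O)$ has its first active object $o$ outside $\mathcal O$, add $o$ to $\mathcal O$. If $o$ is a link, also add the stars of its ends. When the process stops, the top objects and pointers of $\mathcal O$ agree on $\Gamma(\mathcal O)$ with the true ones.

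Suppose $|\mathcal O|=O(L)$, and let $N=(\log n)^{O(1)}$ bound the number of atoms met by $\Gamma(\mathcal O)$. Call an atom $a$ *known* if $S_a\in\mathcal O$. The next object belongs to the following list, which is determined by $\mathcal O$. The last column bounds its probability of being active, given that the objects of $\mathcal O$ are active.

| Next object | Candidates | Probability |
|---|---|---|
| star | $NA^{14}$ | $p$ |
| link with no known end | $NA^{25}$ | $p^2$ |
| link with one known end | $(N+1)\lvert\mathcal O\rvert A^{13}$ | $p$ |
| link with two known ends | $\lvert\mathcal O\rvert^2$ | $1/A$ |

For the third row, let $a$ be the known end. If the atom in question is outside $S_a$, use (S2). Otherwise the link precedes the active object $S_a$, and (S3) applies.

Since $p=A^{-20}$, the probabilities of all candidates sum to at most $A^{-1/2}$. Summing over sequences of candidates, the process lasts $r=O(L)$ steps with probability at most $A^{-r/2}$.

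Take $r=C'L$ for a large constant $C'$, and a union bound over the $e^{O(L^2)}$ tests. With probability $1-o(1)$, every test whose initial objects are active stops with $|\mathcal O|=O(L)$.

**Step 6: distances.** Fix such a test, its final set $\mathcal O$, and $\Gamma=\Gamma(\mathcal O)$. For $v\in\Gamma$, let $\nu(v)$ be the number of top objects on its trajectory. The true pointer path from $\operatorname{end}(v)$ starts with $\psi_1\le D_*/n$ and sees at most $n$ top objects. Applying (4) twice gives
$$d(v,f(v))=O\big(D_*(1+\nu(v))\big).\tag{5}$$
Single-vertex tests now give property 1.

Group the vertices of $\Gamma$ by the value of $\operatorname{end}(\cdot)$. There are at most $b+|\mathcal O|$ groups. The map $f$ is constant on each group, and every trajectory stays in one group.

Label each edge $xy$ of $\Gamma$ by $\max(\psi(x),\psi(y))$. Identify each group to a single node, and take a minimum spanning tree for these labels. For $u,v\in\Gamma_0$, let $Q$ be the tree path between their groups.

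Each edge $xy$ of $Q$ has $d(x,y)=O(D_*)$, and $f(x),f(y)$ are equal or adjacent in the minor. By (5),
$$\Delta(u,v)=O(D_*)\sum_{xy\in Q}\big(1+\nu(x)+\nu(y)\big).$$
We show that the sum is $O(|Q|+|\mathcal O|)$.

Fix $o\in\mathcal O$, and consider the groups containing a vertex with top object $o$. By (R2), they are connected to each other by edges of label at most $\psi_o$. A path in a minimum spanning tree minimizes the largest label. So all edges of $Q$ between the first and last such groups on $Q$ have label at most $\psi_o$.

Suppose $o$ is counted in $\nu(x)$ for an endpoint $x$ of an edge of $Q$, but is not the top object of $x$. Then $x$ lies in one of these groups, and the edge has label at least $\psi(x)>\psi_o$. So the edge either enters the first such group or leaves the last. Each object is therefore counted in this way at most twice. The top objects of the endpoints themselves contribute at most $2|Q|$.

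Hence $\Delta(u,v)=O(D_*(b+L))$. The two kinds of tests give properties 2 and 3. ∎

## 8. Proof of Theorem 1

A cell of leaf $i$ contains at least $2A^{25}$ atoms of $Y_i$, and an atom has at most $A^{25}$ neighbours in $\mathcal E$. So with probability $1-o(1)$:

> **(6)** For every atom $a$ and every $i$, each cell of leaf $i$ contains an active atom of $Y_i$ that is not adjacent to $a$ in $\mathcal E$.

Fix an outcome satisfying (6) and the conclusions of Lemmas 5 and 10. Take the minor of Lemma 10. The function $\Delta$ obeys the triangle inequality, and by Lemma 10(1) every edge $uv$ of $G$ satisfies
$$\Delta(u,v)\le w(uv)+O(L)\big(D(u)+D(v)\big).\tag{7}$$

Say that a pair $u,v$ *costs* $r$ if $\Delta(u,v)\le rD(u)$. In each of steps (a)–(d), the vertices involved are within distance $O(h)$ of one another. By (1), their values of $D$ agree up to a constant factor, so we may add costs. An edge of length $O(h)$ costs $O(L)$, and a local pair costs $O(hL)$.

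**(a) Two vertices of one cell cost $O(h^2L)$.** Join them inside the cell by a path of length $O(h)$, and cut it into $O(h)$ unit paths. The ends of each unit path are joined by three local pairs, through the net points of their atoms.

**(b) Two vertices of type $\tau$ at distance at most $2h+2$ in $G^\circ[X_\tau]$ cost $O(h^2L)$.** By (2), each reaches a vertex of type $\tau$ in the leaf region through at most $2h$ blocks and attaching edges. This costs $O(h^2L)$. If $\tau$ is a sparse type, the two vertices reached lie in one block. If they lie in one cell, use (a).

Otherwise they lie in different cells of some leaf $i$. By (6), these cells contain active atoms $a,a'\in Y_i$, one in each, that are not adjacent in $\mathcal E$. Inside $X_\tau$, these atoms are joined by a path of length at most
$$2h+2+4ch+4(K+c)\le20ch.$$
Since $X_\tau$ avoids $Y_{i+1}$, Lemma 5 gives an active cable between $a$ and $a'$. Apply Lemma 10(3) once and (a) twice.

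**(c) The ends of a request cost $O(h^2L)$.** Let the request run from $x$ to $y$ and have time $t$. By maximality, some selected request of the same class, from $x'$ to $y'$, has its body within distance $2h$ of our body in $G^\circ[X_t]$.

For both types $\tau$ of this class we have $X_t\subseteq X_\tau$, and all vertices of type $\tau$ lie in $X_\tau$. So (b) applies to $x,x'$ and to $y,y'$. The two ends of the selected bridge form a local pair, and one further edge leads to $y'$.

**(d) The ends of a unit path cost $O(h^3L)$.** Split the path at its records and at the records of its reversal. Between two consecutive records in either direction, the subpath is a request. The subpath between the first and last vertices of least time is also a request, unless it is a single vertex. By Lemma 6 there are $O(h)$ requests.

**(e) Terminal pairs.** Let $P$ be a minimum-weight path between two terminals. By the triangle inequality, we may assume that it has no inner terminal. Cut its inner vertices greedily into maximal unit paths $P_1,\dots,P_r$, with first vertices $v_1,\dots,v_r$.

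The path $P_i$ together with the following edge has weight at least $D(v_i)/(2h)$. Otherwise $D>D(v_i)/2$ along it, so it would avoid $T$ and have length less than 1, contradicting maximality. Hence
$$\sum_iD(v_i)\le2h\,w(P).$$
Apply (d) to each $P_i$, and (7) to the remaining edges. The distance in the minor between the two terminals is at most
$$w(P)+O(h^3L)\sum_iD(v_i)=O(h^4L)\,w(P).$$
Since $n=O(k^4)$, the distortion is $O(\sqrt{\log k}\,(\log\log k)^4)$. ∎

Two questions remain: whether the $\log\log k$ factors can be removed, and whether such a minor can be found in polynomial time.
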